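\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}\def\R{\mathbb{R}}\def\C{\mathbb{C}}
\def\F{\mathbb{F}}\def\E{\mathbb{E}}\def\cU{\mathcal{U}}\def\cV{\mathcal{V}}
\DeclareMathOperator{\rk}{rk}\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ext}{Ext}\DeclareMathOperator{\Hom}{Hom}

\begin{document}
\title{Rational concordance of fibered knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify fibered knots up to rational concordance. A fibered knot is
rationally slice if and only if its closed monodromy can be reduced to nothing
by compressions and by cancellations of amphichiral pieces. The criterion is the
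same in both categories, so every topologically slice fibered knot is smoothly
slice in a $\Z[1/2]$-homology ball. The rational concordance class of a fibered
knot is represented by a unique monodromy of minimal genus. As a corollary, we
determine which fibered knots are rationally concordant to their reverses.
\end{abstract}
\maketitle

\section{Introduction}

A knot in $S^3$ is \emph{rationally slice} if it bounds a disk in a rational
homology 4-ball. Knots $K_0$ and $K_1$ are \emph{rationally concordant} if
$K_0\#-K_1$ is rationally slice. Both notions have a smooth and a topological
(locally flat) version. Kim \cite{Kim} showed that a knot $K$ need not be
rationally concordant to its reverse $\tau(K)$, by applying the $\rho$-invariants
of Cochran, Orr, and Teichner \cite{COT} and Cha \cite{Cha} to suitable
satellites. Obstructions of this kind give necessary conditions for rational
concordance. In this paper we give a necessary and sufficient condition, valid
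for all fibered knots.

Casson and Gordon \cite{CG} proved that a fibered knot is homotopy ribbon in a
homotopy 4-ball exactly when its closed monodromy extends over a handlebody.
Bonahon \cite{Bon}, Miyazaki \cite{Miy}, Baker \cite{Bak}, and Agol and Ren
\cite{AR} analyzed such extensions. Their results apply to concordance only if
one assumes the slice--ribbon conjecture. In the rational setting even the
conclusion of Casson and Gordon fails, since negative amphichiral knots are
rationally slice \cite{Kaw,DLS}. We show that amphichirality is the only new
phenomenon.

Let $\varphi$ be an orientation-preserving diffeomorphism of a closed oriented
surface $\Sigma$, possibly disconnected. Spherical components are always
discarded. We consider two \emph{moves}.
\begin{itemize}
\item \emph{Compression.} Extend $\varphi$ over a compression body with outer
boundary $\Sigma$, and pass to the inner boundary.
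\item \emph{Cancellation.} Let $F\subset\Sigma$ be a compact subsurface whose
components are permuted transitively by $\varphi$. Let $\iota$ be a free
orientation-reversing involution of $F$ commuting with $\varphi$. Delete the
interior of $F$ and glue the resulting boundary circles in pairs by $\iota$.
\end{itemize}
For $c\ge1$, let $\varphi_c$ permute $c$ copies of $\Sigma$ cyclically, with
return map $\varphi$. It has the same mapping torus as $\varphi$. The following is
our main result.

\begin{theorem}\label{main}
For a fibered knot $K$ in $S^3$ with closed monodromy $\varphi$, the following are
equivalent.
\begin{enumerate}
\item $K$ is topologically rationally slice.
\item $K$ bounds a smooth disk in a smooth $\Z[1/2]$-homology 4-ball, with
exterior fibering over $S^1$.
\item For some $c$, a finite sequence of moves takes $\varphi_c$ to the empty
surface.
\end{enumerate}
\end{theorem}

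Dunfield and Gong \cite[Conjecture 1.16]{DG} conjecture that a topologically slice
hyperbolic fibered knot is smoothly slice. Sums and inverses of fibered knots are
fibered, so Theorem~\ref{main} gives the rational analogue for all fibered knots.

\begin{corollary}
Fibered knots that are topologically rationally concordant are smoothly
rationally concordant.
\end{corollary}

The Heegaard Floer invariants tau, $\epsilon$, $\nu^+$, and $\Upsilon$ are
invariants of smooth rational concordance (see \cite{HKPS}). On fibered knots they
are therefore invariants of \emph{topological} concordance. In particular, the
positive Whitehead double of the right-handed trefoil is not smoothly concordant
to any fibered knot.

To describe the classes themselves we must allow knots in other 3-manifolds. Call
$\varphi$ \emph{admissible} if each component of its mapping torus has $b_1=1$,
and $f(1)=\pm1$ for each non-cyclotomic irreducible factor $f$ of its
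characteristic polynomial. A \emph{fibered pair} is a compact connected oriented
surface $F$ with one boundary circle, together with a diffeomorphism fixing
$\partial F$ pointwise whose extension to the capped surface is admissible. Pairs
are taken up to conjugacy and isotopy rel boundary. A fibered knot in $S^3$ is
determined by its pair. Sum means boundary connected sum, and
$-(F,\varphi)=(-F,\varphi)$ and $\tau(F,\varphi)=(-F,\varphi^{-1})$. A pair is
rationally slice if its closed mapping torus bounds a topological rational
homology circle. This defines rational concordance of pairs, extending the
notion for knots.

\begin{theorem}\label{unique}
Every rational concordance class of fibered pairs contains exactly one pair of
minimal genus. The group of these classes is a direct sum of copies of $\Z$ and
$\Z/2$.
\end{theorem}

Thus the subgroup generated by fibered knots in either rational concordance group
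has no torsion of order greater than two, and no nonzero infinitely divisible
element. For ordinary smooth concordance, Agol and Ren \cite{AR} obtain analogous
uniqueness and torsion statements assuming the slice--ribbon conjecture (and, for
torsion, the smooth Poincar\'e conjecture).

\begin{corollary}\label{reverse}
A fibered knot $K$ is rationally concordant to $\tau(K)$ if and only if the pair
of minimal genus in its class is equal to its own reverse. If $\Delta_K$ is
irreducible and no $\Delta_K(t^c)$ has the form $f(t)f(t^{-1})$ up to units, then
this happens only when $K$ is isotopic to $\tau(K)$.
\end{corollary}

For the second sentence, the rational Fox--Milnor condition (\cite{Cha}, or
Proposition~\ref{levels}(1)) shows that $\Delta_K$ divides the polynomial of every
pair in the class of $K$. So $K$ has minimal genus. The hypothesis holds whenever
$\Delta_K$ is irreducible and has a root on the unit circle.

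We do not settle the integral version of Theorem~\ref{main}.

\begin{question}
If a fibered knot is topologically slice in $B^4$, do compressions alone suffice?
\end{question}

To prove Theorem~\ref{main}, we map the fiber to a locally indicable quotient $G$
of the fundamental group of the infinite cyclic cover of the disk exterior.
Following Casson and Gordon, we compress until the fiber is $\pi_1$-injective. For
a homotopy ribbon disk nothing would remain. In general there remains a Lagrangian
over a division ring containing $\C G$. Our main observation is that its ``group
of definition'' is finitely generated, is invariant under the monodromy, and
virtually acts acylindrically on a tree. The Rips machine then forces the
pseudo-Anosov pieces to occur in mirror pairs. Signatures and a counting argument
account for the rest of the monodromy.

Section~\ref{obs} constructs $G$ and the Lagrangians. Section~\ref{single} finds
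the partner of a single pseudo-Anosov piece. Theorems~\ref{main} and~\ref{unique}
are proved in Sections~\ref{proof} and~\ref{proof2}. Throughout, $\Z_p$ and $\Q_p$
are the $p$-adic integers and numbers.

\section{Rational sliceness obstructions}\label{obs}

We begin with the constructive direction.

\begin{lemma}\label{moves}
Moves preserve admissibility. Suppose that moves take an admissible $\varphi$,
with connected mapping torus $M$, to the empty surface. Then $M$ bounds a smooth
rational homology circle $W$ which fibers over $S^1$ and has
$H_1(W,M;\Z[1/2])=0$.
\end{lemma}

\begin{proof}
A move extends $\varphi$ over a cobordism. This is either the compression body,
or $\Sigma\times I$ with the mapping cylinder of $F\to F/\iota$ attached. Let $X$
be its mapping torus, a cobordism from a connected $M$ to $M'$. Then $H_1(X,M)$ is
$0$ or $\Z/2$, so $b_1(X)=1$. If $M'$ has $n$ components, then $b_3(X)=n$ by
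duality, and $b_2(X)=n$ since $\chi(X)=0$. Hence $b_1(\partial X)\le n+1$, and
each component of $M'$ has $b_1=1$. No new non-cyclotomic factor appears. For a
compression the new homology is a subquotient of the old, and for a cancellation
this follows from Mayer--Vietoris. Stacking the cobordisms gives $W$, and the same
computation with $n=0$ gives its rational homology.
\end{proof}

\subsection{A quotient of the fundamental group}
From now on $M$ is the connected mapping torus of an admissible diffeomorphism,
and $M=\partial W$ for a compact topological rational homology circle $W$. An
epimorphism $\deg\colon\pi_1W\to\Z$ restricts on $M$ to $c\ge1$ times the
primitive fibration class. Replacing the monodromy by $\varphi_c$, we write
$(\Sigma,\varphi)$ for the fiber and monodromy of $\deg|_M$. Let $W_\infty$ be the
infinite cyclic cover, and let $t$ be an element of degree one.

Fix a prime $p$ such that $H_*(W;\F_p)\cong H_*(S^1;\F_p)$. Take it so large that
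it divides the period of no periodic piece in a Nielsen--Thurston decomposition of
$\Sigma$, or of any surface obtained by compressing $\Sigma$. This is possible
because these periods are bounded in terms of $\Sigma$.

Call a group \emph{good} if it is poly-$\Z$ and has a nilpotent normal subgroup of
$p$-power index. Good groups are residually $p$, and are closed under subgroups
and finite products. Divide $\pi_1W_\infty$ and $\pi_1W$ by the intersection of
the kernels of all homomorphisms from $\pi_1W_\infty$ to good groups. We get
\[
1\to G\to\Gamma\xrightarrow{\deg}\Z\to1 .
\]
The group $G$ is residually poly-$\Z$, so $G$ and $\Gamma$ are locally indicable.

A \emph{level} is a subgroup $U\le G$ of $p$-power index which is normal in
$\Gamma$ and contains the kernel of a good quotient. Since $H_1(G;\F_p)$ is
finite, $G$ has finitely many normal subgroups of each $p$-power index. So the
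levels intersect trivially. Put $\widehat G=\varprojlim G/U$.

Let $W_U\to W_\infty$ and $\Sigma_U\to\Sigma$ be the $G/U$-covers. The
$\F_p$-homology of $W_\infty$ is finite-dimensional by the Wang sequence, and
hence so is that of its $p$-cover $W_U$. Since $W_U$ is an infinite cyclic cover
of a compact manifold, $H_*(W_U;\Q)$ is also finite-dimensional.

Let $R_U^k$ be the largest finitely generated torsion-free nilpotent quotient of
$\pi_1W_U$ of class at most $k$. Intersecting its kernel with that of the good
quotient in the definition of $U$ gives the kernel of a good quotient. So $R^k_U$
is a quotient of $U$, and the map to its pro-$p$ completion extends to the closure
of $U$ in $\widehat G$. Every nontrivial element of $G$ has a power which is
nontrivial in some $R_U^k$. Put $A_U=R^1_U\otimes\Q$.

\begin{proposition}\label{levels}
Let $U$ be a level.
\begin{enumerate}
\item The kernel of $H_1(\Sigma_U;\Q)\to A_U$ is a Lagrangian.
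\item The commutator subalgebra of the Malcev Lie algebra of $R^2_U$ is the
cokernel of $H_2(W_U;\Q)\to\Lambda^2A_U$.
\item No quotient $\Gamma$-module of $H_2(W_U;\Q)$ has a nonzero invariant vector.
\end{enumerate}
\end{proposition}

\begin{proof}
Take the Malcev Lie algebra of the class $k$ quotient of $\pi_1W_U$. Divide by
the ideal generated by the primary components of $t$ whose eigenvalues are not
algebraic units. The group $\pi_1W_U$ is generated by finitely many $t$-orbits,
and in the quotient their logarithms span a finitely generated abelian group. So
the image of $\pi_1W_U$ is finitely generated. Conversely, $t$ has only unit
eigenvalues on $R_U^k$. Hence this quotient is the Lie algebra of $R_U^k$.

Now (2) follows from the five-term exact sequence. By Milnor duality \cite{Mil},
the kernel of $H_1(\Sigma_U;\Q)\to H_1(W_U;\Q)$ is a Lagrangian. The image has only
unit eigenvalues, so it injects into $A_U$. This proves (1). For (3), the
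$G$-invariants of a quotient of $H_2(W_U;\Q)$ form a quotient of
$H_2(W_\infty;\Q)$. On the latter $t-1$ is invertible, because $H_2(W;\Q)=0$.
\end{proof}

The next statement is a version of the loop theorem of \cite{CG}.

\begin{proposition}\label{compress}
The map $\varphi$ extends over a compression body $Y$ such that
$\pi_1M\to\Gamma$ factors through an injection of the fundamental group of the
mapping torus of $Y$. Proposition~\ref{levels}(1) also holds for the inner
boundary $\Sigma'$ of $Y$.
\end{proposition}

\begin{proof}
Take two closed curves in the $G$-cover of $\Sigma$. For small $U$, their
algebraic intersection number equals that of their images in $\Sigma_U$, which is
zero by Proposition~\ref{levels}(1). So the cover is planar. By Maskit's theorem
\cite{Mas}, the subgroup defining a regular planar cover of a closed surface is
normally generated by powers of disjoint simple closed curves. Since $G$ is
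torsion-free, the curves themselves lie in it. They define $Y$, and $\varphi$
extends because it preserves the kernel. The kernel for $\Sigma'_U$ is a
symplectic reduction of that for $\Sigma_U$.
\end{proof}

\subsection{Division rings}
For a countable locally indicable group $H$, let $\cU(H)$ be the algebra of
operators affiliated to its von Neumann algebra. Let $D(H)$ be the division
closure of $\C H$ in $\cU(H)$. We use the following results.
\begin{itemize}
\item[(D1)] $D(H)$ is a division ring, and it is Hughes-free \cite{JL}. Thus for
finitely generated $S\le H$ and an epimorphism $S\to\Z$ with kernel $S_0$, the
ring $D(S)$ is the Ore field of $D(S_0)[z^{\pm1}]$, and its elements have Laurent
expansions. Ranks over $D(H)$ are von Neumann ranks. For matrices over $\Z H$ they
are limits of normalized ranks along any residual chain of finite, or of
poly-$\Z$, quotients \cite[Chapter 13]{Luck}.
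\item[(D2)] There is a complexity function from $D(H)$ to a well-ordered set,
unchanged under multiplication by $H$, with the following property. If $x$ is not
a scalar multiple of a group element, then $x=yg$ with $g\in H$ and $y\in D(S)$.
Here $S\ne1$ is finitely generated, and for any epimorphism $S\to\Z$ each term of
the Laurent expansion of $y$ has smaller complexity than $x$
(\cite{DHS}, \cite[Sections 4 and 5]{JL}).
\item[(D3)] For $\rho\colon H\to GL_n(\C)$, the map $h\mapsto\rho(h)h$ extends to
a ring homomorphism $D(H)\to M_n(D(H))$ \cite{KS}.
\item[(D4)] Suppose that $H$ is residually (locally indicable and amenable), and
let $\E$ be a division ring. The rank of a matrix over the Hughes-free division
ring of $\E H$ is at least its rank under any homomorphism from $\E H$ to a
division ring \cite{J1}.
\end{itemize}

Let $H\le G$, let $\E$ be a division $\C$-algebra, and let
$A\colon H\to GL_l(\E)$ have locally indicable amenable image $S$. Then every
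matrix $X$ over $\C H$ satisfies
\begin{equation}\label{rank}
\rk_\E A(X)\le l\cdot\rk_{D(H)}X .
\end{equation}
Indeed, $S$ is left-orderable, so $s\mapsto A(s)s$ takes nonzero elements of
$\C S$ to non-zero-divisors of $M_l(\E S)$. It therefore extends to the Ore
fields, and multiplies ranks by $l$. Now apply (D4) to the augmentation
$\E S\to\E$ and to $\C H\to D(S)$.

Write $D=D(G)$ and $V=H_1(\Sigma';D)$, with its nonsingular intersection form
$\lambda$.

\begin{proposition}\label{lagr}
The kernel $L$ of $V\to H_1(G;D)$ is a $\Gamma$-invariant Lagrangian.
\end{proposition}

\begin{proof}
The surface $\Sigma'$ bounds a compact 3-manifold over $BG$, so $L$ contains a
Lagrangian. Also $L$ is the kernel of $V\to H_1(X;D)$ for some finite complex $X$
over $BG$. The map $H_1(\Sigma'_U;\Q)\to H_1(X_U;\Q)$ has at least half rank for
every $U$. So $\dim L\le\frac12\dim V$ by (D1).
\end{proof}

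\begin{lemma}\label{support}
For each nonzero $x\in D$ there is a smallest coset $Sg\subset G$ with
$x\in D(S)g$. The subgroup $S$ is finitely generated.
\end{lemma}

\begin{proof}
We have $x\in\cU(S)g$ exactly when the Fourier support of the bounded operator
$x(1+x^*x)^{-1/2}$ lies in $Sg$. So there is a smallest such coset. It suffices to
prove $D\cap\cU(S)=D(S)$ for all $S$. Finite generation then follows from
minimality, since a rational expression involves finitely many group elements.

We use an elementary fact. Let $\E\subset\E'$ be division $\C$-algebras, and let
$f\in\E'(\omega)$ be a rational function of a central variable. Suppose that
infinitely many values of $f$ at complex points lie in $\E$, or that all its
Laurent coefficients at $0$ do. Then $f\in\E(\omega)$. Indeed, in both cases the
equation $q_1f=q_2$, for polynomials of bounded degree, is a linear system over
$\E$. It has a nonzero solution over $\E'$, and hence over $\E$.

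Let $x\in D\cap\cU(S)$ and induct on complexity. Write $x=yg$ with $y\in D(S_1)$
as in (D2). The cosets $S$ and $S_1g$ meet, so we may take $g\in S$. Then
$y\in\cU(S\cap S_1)$. Choose an epimorphism $\xi\colon S_1\to\Z$. For
$|\omega|=1$, apply the automorphism $s\mapsto\omega^{\xi(s)}s$ to $y$. This gives
a rational function $f(\omega)$ with values in $D\cap\cU(S)$, whose Laurent
coefficients are the terms of $y$. By the fact, these terms lie in
$D\cap\cU(S)$. By induction they lie in $D(S)$. By the fact again,
$y=f(1)\in D(S)$.
\end{proof}

For free groups, the next lemma is a consequence of \cite{J2}.

\begin{lemma}\label{stab}
Let $R$ be a nonabelian finitely generated free or closed orientable surface
group. Let $R$ act on a $D(R)$-vector space $N$ by $r\cdot m=rm+\delta(r)$, with no
global fixed point. Then each point stabilizer $Z$ is finitely generated and has
infinite index.
\end{lemma}

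\begin{proof}
A nontrivial element fixes at most one point, since $r-1$ is invertible. So $Z$
contains no nontrivial normal subgroup. Hence it has infinite index and is free.

The ring $D(R)$ is a universal localization of $\C R$ of flat dimension at most
one (see \cite{HL}; in the closed case, invert the full matrices over the free
kernel of $R\to\Z$ and then take Ore fractions). So $D(R)$-modules are closed
under extensions, and $\Tor_1^{\C R}(D(R),-)$ vanishes on them and on their
$\C R$-submodules. Call such submodules \emph{tame}. Tame modules are closed under
products. They are closed under diagonal tensor products, because
$D(R)\otimes_\C D(R)\subset D(R\times R)$. They are closed under extensions,
because $\Ext^2_{\C R}(X,N')=\Hom_{D(R)}(\Tor_2^{\C R}(D(R),X),N')=0$ for every
$X$ and every $D(R)$-module $N'$.

Identify $R/Z$ with an orbit in $N$. Polynomials separate points, so
$m\mapsto((m,1)^{\otimes k})_k$ embeds $\C[R/Z]$ in
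$\prod_k(N\oplus\C)^{\otimes k}$. The augmentation kernel lands in the product of
the kernels of $(N\oplus\C)^{\otimes k}\to\C$, so it is tame. This kernel is
$I_R/\C R\,I_Z$, where $I$ denotes the augmentation ideal. Therefore
$D(R)\otimes I_Z$ injects into $D(R)\otimes I_R$, and $Z$ has finite rank.
\end{proof}

\section{A single pseudo-Anosov piece}\label{single}

Decompose an invariant surface, $\Sigma$ or $\Sigma'$, into annuli and
\emph{pieces} permuted by $\varphi$. On each piece the return map is periodic,
pseudo-Anosov, or (on a torus) Anosov. The group $\Gamma$ acts on the $G$-cover of
the surface. A \emph{sheet} is a component of the preimage of a pseudo-Anosov
piece. If the piece is $\pi_1$-injective in $G$, then the stabilizer of the sheet
in $\Gamma$ is the fundamental group of an oriented hyperbolic 3-manifold of finite
volume. Call the decomposition \emph{paired} if
\begin{itemize}
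\item the annuli, tori, and pseudo-Anosov pieces are $\pi_1$-injective in $G$, and
\item the set of sheets has a free $\Gamma$-equivariant involution, under which
partners have the same stabilizer in $\Gamma$ and give opposite orientations to
the corresponding 3-manifold.
\end{itemize}

\begin{theorem}\label{pairing}
The Nielsen--Thurston decomposition of $\Sigma'$ is paired.
\end{theorem}

A \emph{plane} is a component of the $G$-cover of $\Sigma'$ lying over a component
of genus at least two. Planes are simply connected. We write $G_P$ for the
stabilizer of $P$ in $G$.

\begin{lemma}\label{two}
A nonabelian finitely generated subgroup $R\le G$ stabilizes at most two planes.
If it stabilizes two, they give opposite intersection forms on $H_1(R;D(R))$. If
it stabilizes a plane, then $H_1(R;D(R))\to H_1(G;D)$ is nonzero.
\end{lemma}

\begin{proof}
A plane $P$ stabilized by $R$ gives a map $i_P\colon H_1(R;D(R))\to V$. It also
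gives the intersection form $\lambda_P$ of $P/R$. This form is nonzero, because
$\chi(R)<0$ and essential circles are $D(R)$-acyclic. Compute
$\lambda(i_Px,i_{P'}y)$ on chains. The translates by elements of $R$ contribute
$\lambda_P(x,y)$ if $P=P'$, and zero otherwise. The other terms lie in
$\sum_{g\notin R}D(R)gD(R)$. This sum meets $D(R)$ trivially: clear denominators on
both sides in the von Neumann algebra of $R$, and apply the conditional
expectation.

Since $L$ is isotropic, it cannot contain the image of $i_P$. If $P'\ne P$, then
$L$ contains the image of $i_P-i_{P'}$, so $\lambda_P+\lambda_{P'}=0$. Three
nonzero forms cannot be pairwise opposite.
\end{proof}

Fix a sheet $\widetilde F$ in a plane $P$, with stabilizer $G_F$ in $G$. We must
find a second plane stabilized by a finite index subgroup of $G_F$.

\begin{lemma}\label{defn}
There are a finitely generated group $H$ with $G_P\le H\le G$, and an
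$H$-invariant set $\mathfrak c\ni P$ of planes, with the following properties.
The stabilizer of $P$ in $\Gamma$ normalizes $H$. The quotient
$\Sigma_{\mathfrak c}$ of the union of these planes by $H$ is a closed surface.
The form on $H_1(\Sigma_{\mathfrak c};D(H))$ has a Lagrangian.
\end{lemma}

\begin{proof}
For a plane $Q$, let $V_Q=H_1(G_Q;D(G_Q))\subset V$. Consider $G$-invariant
partitions of the set of planes. For a part $\mathfrak c$ with stabilizer
$H_{\mathfrak c}$, put
$V_{\mathfrak c}=\sum_{Q\in\mathfrak c}D(H_{\mathfrak c})V_Q$. Say that the
partition \emph{carries} $L$ if the sets $L\cap V_{\mathfrak c}$ span $L$.

Choose representatives of the finitely many $G$-orbits of planes, and bases of
their spaces $V_Q$. Together these form a basis $\{e_\alpha\}$ of $V$, with
$e_\alpha\in V_{Q_\alpha}$. Let $e_\alpha+\sum_\beta x_{\alpha\beta}e_\beta$ be the
reduced echelon basis of $L$. This basis is unique. Hence a partition carries $L$
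exactly when each of these vectors lies in $V_{\mathfrak c}$, for the part
$\mathfrak c$ containing $Q_\alpha$.

For $x_{\alpha\beta}\ne0$, let $Sg$ be the coset given by Lemma~\ref{support}. The
condition says that $Q_\alpha$, $gQ_\beta$, and $sgQ_\beta$ lie in one part, for
$s$ in a finite generating set of $S$. So there is a finest partition carrying
$L$, generated by finitely many $G$-orbits of pairs. By uniqueness it is
$\Gamma$-invariant.

Let $\mathfrak c$ be its part containing $P$, and let $H=H_{\mathfrak c}$. Then
$H$ acts on a connected graph with vertex set $\mathfrak c$, with finite quotient
and finitely generated vertex stabilizers. So $H$ is finitely generated. Finally,
$V$ is the orthogonal sum of the spaces
$D\otimes_{D(H_{\mathfrak c})}V_{\mathfrak c}$, one for each orbit of parts, and
$L$ splits accordingly. Thus $L\cap V_{\mathfrak c}$ is the required Lagrangian.
\end{proof}

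Call an action on a simplicial tree \emph{acylindrical} if no nontrivial element
fixes two adjacent edges. The use of cyclic covers in the next lemma goes back to
Baumslag and Pride; see also Osin \cite{Osin}. The difficulty here is that $H$ may
not be finitely presented.

\begin{lemma}\label{tree}
Some finite index subgroup $H_1\le H$ acts acylindrically on a tree $T$ so that
$R=G_F\cap H_1$ has the following properties. The surface $\widetilde F/R$ has
genus at least two. Each vertex stabilizer in $R$ lies in a finitely generated
subgroup of infinite index in $R$.
\end{lemma}

\begin{proof}
By the Riemann--Hurwitz formula, there is a level $U$ for which
$\widetilde F/(G_F\cap U)$ has genus at least two. Its homology is not isotropic,
so some homomorphism $U\to\Z$ is nonzero on $G_F\cap U$. We obtain a finite index
subgroup $H_0\le H\cap U$, a homomorphism $\xi\colon H_0\to\Z$, and $z\in G_F$ with
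$\xi(z)=1$.

Choose generators $z,x_1,\dots,x_r$ of $H_0$ with $\xi(x_j)=0$, including a
generating set of $G_F\cap H_0$. Choose finitely many relators whose Fox
derivatives span, over $D(H_0)$, those of all relators. We may assume that they
are words in the elements $x_{j,i}=z^ix_jz^{-i}$ with $0\le i\le q$.

Take $n>2qr+1$ and $H_1=\xi^{-1}(2n\Z)$. Reidemeister--Schreier rewriting gives a
finitely presented group $\Pi$ mapping onto $H_1$, with generators $u=z^{2n}$ and
$x_{j,i}$ for $0\le i<2n$. By restriction of scalars, the Fox derivatives of its
relators span those of all relators of $H_1$. So they present
$\Omega=D(H_1)\otimes I_{H_1}$. Write $dh=1\otimes(h-1)\in\Omega$.

Say that $x_{j,i}$ has type 1 if $q\le i<n$, and type 2 if $i\ge n+q$. Call the
other $2qr+1$ generators shared. No relator of $\Pi$ involves both types.
Therefore
\[
\Omega/\langle dx: x\text{ shared}\rangle=N_1\oplus N_2,
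\]
where $N_\varepsilon$ is spanned by the generators of type $\varepsilon$. For the
same reason, sending each generator $x$ to $(dx,x)$ defines a homomorphism
\[
\Psi\colon\Pi\to(N_1*N_2)\rtimes H_1=(N_1\rtimes H_1)*_{H_1}(N_2\rtimes H_1).
\]

\emph{Claim: $\Psi$ factors through $H_1$.} Suppose that $w\in\Pi$ is trivial in
$H_1$ and that $\Psi(w)=m_1\cdots m_k$ is a nonempty reduced word, with
$m_i\in N_{\varepsilon_i}$. The length of this reduced word is determined by the
ranks of finitely many matrices over $\Z H_1$. By (D1), we may replace $D(H_1)$ by
$D(Q)$, for a poly-$\Z$ quotient $Q$, without changing these ranks or the rank
$\nu$ of the Fox matrix of $\Pi$.

Choose linear functionals $f_i\colon N_{\varepsilon_i}\to D(Q)$ with
$f_i(m_i)\ne0$. The division ring $\E=D(Q^k)$ contains $k$ commuting copies of
$D(Q)$. Write $y^{(i)}$ for the $i$th copy of $y$. The formulas
\[
h\mapsto\operatorname{diag}\bigl(h^{(1)}\cdots h^{(k)},\,h^{(2)}\cdots h^{(k)},
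\dots,h^{(k)},1\bigr),\qquad
N_\varepsilon\ni m\mapsto1+\sum_{\varepsilon_i=\varepsilon}f_i(m)^{(i)}E_{i,i+1}
\]
define a triangular representation of $(N_1*N_2)\rtimes H_1$ over $\E$, and hence
one of $\Pi$. The upper right entry of $w$ is $\prod_if_i(m_i)^{(i)}\ne0$.

We show by induction that the upper left $l\times l$ block factors through $H_1$.
For $l=k+1$ this is a contradiction. The case $l=1$ is clear. Divide the block of
size $l+1$ by $h^{(l+1)}\cdots h^{(k)}$. It becomes
$\bigl(\begin{smallmatrix}A&\delta\\0&1\end{smallmatrix}\bigr)$, where $A$ is a
representation of $H_1$ by induction, and $\delta$ is a cocycle on $\Pi$. Each
diagonal entry of $A$ extends to an embedding $D(Q)\to\E$. So under $A$ the Fox
matrix of $\Pi$ has rank at least $l\nu$. The image of $A$ is an extension of $Q$
by a torsion-free nilpotent group. By \eqref{rank}, adding the row of any relator
of $H_1$ leaves the rank at most $l\nu$. Hence $\delta$ vanishes on all relators of
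$H_1$. This proves the claim.

Let $T$ be the Bass--Serre tree of the amalgam. The edges at a vertex correspond
to the points of $N_1$ or $N_2$. A nontrivial element of $H_1$ fixing the vertex
acts on them affinely, with linear part a nontrivial element of $H_1$. So it fixes
at most one, and the action is acylindrical.

By Lemma~\ref{two} and restriction of scalars, $H_1(R;D(H_1))$ has image of
dimension at least $2n$ in $\Omega$. So $dR$ spans a subspace of dimension at
least $2n+1$. The generators $x_{j,i}\in R$ with $i<n$ and those with $i\ge n$ span
subspaces of equal dimension, which is therefore at least $n$. Since $n>2qr+1$,
the group $R$ moves the origin in its affine action on each $N_\varepsilon$. The
origin is the only fixed point of $u\in R$, so neither action has a global fixed
point. Each vertex stabilizer fixes a point of $N_1$ or $N_2$. Now apply
Lemma~\ref{stab}.
\end{proof}

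We use the Rips machine and the shortening argument in the following form; see
\cite{Sela}, \cite[Theorem 5.1]{Gui}, \cite[Sections 5 and 6]{RS}, and
\cite[Section 5]{GH}. Let $J$ be a finitely generated, torsion-free, one-ended
group containing a nonabelian free group. For a $J$-tree $T$, put
$|T|=\min_x\max_sd(x,sx)$, where $s$ runs over a fixed finite generating set.
Suppose that $T_n$ are acylindrical $J$-trees with $|T_n|\to\infty$. After passing
to a subsequence, the following hold.
\begin{itemize}
\item[(R1)] The trees $T_n/|T_n|$ converge to a nontrivial action on an $\R$-tree
$T_\infty$ with abelian arc stabilizers.
\item[(R2)] $T_\infty$ is a graph of actions whose vertex trees are simplicial,
lines, or of surface type. The group of a surface type vertex is $\pi_1O$ for a
compact surface $O$, and its tree is dual to a filling lamination. It is attached
to the rest of the graph of groups along $\partial O$.
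\item[(R3)] For large $n$, some automorphism of $J$ strictly decreases $|T_n|$ and
restricts to a conjugation on each point stabilizer of $T_\infty$.
\end{itemize}

\begin{lemma}\label{QH}
The group $H_1$ is the fundamental group of a graph of spaces containing a compact
surface $O$, attached only along $\partial O$ and at wedge points, such that $R$
has finite index in $\pi_1O$.
\end{lemma}

\begin{proof}
Let $J$ be the one-ended free factor of $H_1$ containing the closed surface group
$H_1\cap G_P$. Take an element of $\Gamma$ of nonzero degree stabilizing
$\widetilde F$. It normalizes $H$, so a power of it normalizes $H_1$, $J$, and $R$.
This gives an automorphism $\psi$ of $J$ which is pseudo-Anosov on $R$. Let $\ell$
be the translation length function of $T$.

Let $g\in R$ be a nonperipheral simple closed curve. We claim that
$\ell(\psi^ng)\to\infty$. The minimal $R$-subtree of $T$ has finite quotient. So
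if the claim fails, infinitely many $\psi^ng$ are conjugate to products of
boundedly many factors, each in a fixed finite set or in one of finitely many
finitely generated subgroups of infinite index. These subgroups are quasiconvex.
Hence arbitrarily long segments of the geodesics $\psi^ng$ lie within bounded
distance of the convex core of one of them. In the limit, that core contains a leaf
of the attracting lamination. This is impossible for a finitely generated subgroup
of infinite index \cite{SS}.

By (R1), each projective limit of $\ell\circ\psi^n|_R$ is an action with cyclic arc
stabilizers in which the boundary is elliptic. By Skora's theorem \cite{Sko} it is
dual to a measured lamination. These limits form a nonempty compact
$\psi$-invariant set. So along a subsequence the limit is one of the two
laminations fixed by $\psi$.

Among the automorphisms of $J$ agreeing with $\psi^n$ on $R$ up to conjugation,
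choose one for which the twisted tree $T_n$ has $|T_n|$ minimal. Then
$|T_n|\to\infty$. By (R3) and minimality, $R$ fixes no point of $T_\infty$. Its
minimal subtree is therefore dual to an arational lamination. Such a tree is
indecomposable, so it lies in a single vertex tree \cite[Section 1]{Gui}, which
must be of surface type. Thus $R\le\pi_1O$. The boundary subgroups of $R$ are
elliptic, hence peripheral in $O$. So $R$ has finite index.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{pairing}]
Suppose that no finite index subgroup of $G_F$ stabilizes a plane other than $P$.
The group $\pi_1O$ commensurates $R$, so it stabilizes $P$ and then
$\widetilde F$. Hence $\pi_1O=R$.

Let $\Sigma_1$ be the $H_1$-quotient of the union of the planes in $\mathfrak c$.
It maps $\pi_1$-injectively to the graph of spaces. After a homotopy, the preimage
of $O$ is a union of finite covers of $O$. By our supposition there is exactly one,
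of degree $\pm1$. Collapse the complement of $O$, and map $O/\partial O$ with
degree one to a closed surface of genus two. Pulling back a Fuchsian representation
gives $\rho\colon H_1\to SL_2(\R)$ with nonzero Euler number on $\Sigma_1$.

By Meyer's formula \cite{Mey}, the signature of $H_1(\Sigma_1;\R^2_\rho)$ is a
nonzero multiple of this Euler number. By the $L^2$-index theorem \cite{Ati}, it
equals the von Neumann signature of $H_1(\Sigma_1;\cU(H_1)\otimes\C^2_\rho)$. On
the other hand, restricting scalars in Lemma~\ref{defn} gives a Lagrangian over
$D(H_1)$. The homomorphism in (D3) takes the involution to the symplectic adjoint,
as it does so on $H_1$. It therefore produces a Lagrangian for the twisted form.
So the signature is zero, a contradiction.

Thus a second plane $P'$ is stabilized by a finite index subgroup of $G_F$. It is
unique by Lemma~\ref{two}. So it is stabilized by the whole stabilizer $\Gamma_F$
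of $\widetilde F$ in $\Gamma$. A lattice in $PSL_2(\C)$ does not split over an
abelian subgroup or embed in a Seifert group, and any discrete faithful image of it
in $PSL_2(\C)$ is a lattice. Hence $\Gamma_F$ has finite index in the stabilizer of
a unique sheet $\widetilde F'\subset P'$. By symmetry the two stabilizers are
equal. The assignment $\widetilde F\mapsto\widetilde F'$ is canonical, hence
equivariant. It reverses orientation by Lemma~\ref{two}.
\end{proof}

\section{Proof of Theorem~\ref{main}}\label{proof}

\begin{proposition}\label{fold}
Suppose that $\Sigma$ or $\Sigma'$ has a paired decomposition. Then, after
possibly doubling $c$, moves take it to the empty surface.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{main}]
Suppose (1). The disk exterior is a rational homology circle bounded by the
0-surgery $M$. Proposition~\ref{compress}, Theorem~\ref{pairing}, and
Proposition~\ref{fold} give (3). Suppose (3). Since $H_1(M)=\Z$ and $\chi(W)=0$,
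the manifold $W$ of Lemma~\ref{moves} is a $\Z[1/2]$-homology circle. Attaching a
2-handle along the meridian gives (2). Clearly (2) implies (1).
\end{proof}

We now prove Proposition~\ref{fold}. By Mostow rigidity, the pairing of sheets is
induced by an orientation-reversing involution of the hyperbolic part of the
mapping torus, which lifts equivariantly to the $\Gamma$-cover. It is free because
$\Gamma$ is torsion-free. The quotient fibers over $S^1$ by Stallings' theorem. So
we may assume that $\varphi$ commutes with a free orientation-reversing involution
$\iota$ of the union of the pseudo-Anosov pieces, and that the map to $B\Gamma$
factors through the quotient.

We may also assume that $\varphi$ has finite order on the boundaries of all pieces.
Then for suitable $N$, the map $\varphi^N$ is the $Ns(a)$-th power of a Dehn twist
on the annulus with core $a$. The number $s(a)\in\Q$ is the \emph{screw number}.

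\subsection{Classes of curves}
Write $\sim$ for conjugacy in $\widehat G$. A power of an oriented core $a$ has a
nonzero rational leading term in the graded Lie algebra of some $R_U^k$. The group
$\widehat G$ acts on this algebra through the finite group $G/U$. Consequently, if
$a^r\sim b^{r'}$ for cores $a,b$ and nonzero $r,r'\in\Z_p$, then $r/r'\in\Q$.
Moreover $r/r'=\pm1$ if $b=\varphi^j(a)$, since a power of $\varphi$ fixes $a$.

Put two cores $a,b$ in the same \emph{class} if $a^r\sim\varphi^j(b)^{r'}$ for some
$j$ and some nonzero $r,r'$. A class is \emph{flipped} if
$a^r\sim\varphi^j(a)^{-r}$ occurs in it. On every other class, choose nonzero
integer weights $w(a)$ on oriented cores such that $w(\varphi a)=w(a)$, and such
that $a^r\sim b^{r'}$ implies $rw(a)=r'w(b)$.

Let $\kappa$ be an unflipped class, and let $\beta\subset\Z_p\setminus\{0\}$ be a
ball. Consider the compact set of conjugates of the elements $a^r$ with
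$a\in\kappa$ and $rw(a)\in\beta$. It is disjoint from the compact set of conjugates
of all other $\Z_p$-powers of cores. It is also disjoint from the closure of the
group of any Anosov torus. Indeed, a finite index subgroup of that group injects in
a single graded piece of some $R^k_U$, so nonzero leading terms in its closure have
infinite $\Gamma$-orbits. For small $U$ we therefore have a $\Gamma$-invariant
\emph{test function} $f\colon G/U\to\{0,1\}$. It equals $1$ on these $a^r$. It
vanishes on all other powers of cores and on the groups of Anosov tori.

\subsection{Blocks}
Form a graph whose vertex set $\cV$ is the set of orbits of pieces, and whose edges
are the orbits of annuli in unflipped classes. It is a forest, since each component
of the mapping torus has $b_1=1$. From now on, ``class'' means unflipped class. A
half-edge $e$ at $v$ is an orbit of $d_e$ boundary circles. With the boundary
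orientation it has a weight $w_e$ and a class $[e]$. Define
\[
\partial\colon\Q^\cV\to\Q^{\{\text{classes}\}},\qquad
\partial v=\sum_{e\text{ at }v}d_ew_e[e].
\]

Let $F_{v,U}$ be the $G/U$-cover of the pieces in $v$, with all boundary circles
capped off. Let $I\subset A_U$ be the span of the lifts of all cores. Restricting
the functionals on $A_U/I$ gives a subspace $\mathcal L_U$ of
$\bigoplus_vH^1(F_{v,U};\Q)$. It is a symplectic reduction of a Lagrangian, so it is
a Lagrangian, and it is $\Gamma$-invariant.

The elements $n\in\Q^\cV$ that preserve every $\mathcal L_U$, acting by
multiplication, form a unital subalgebra. It is spanned by the indicator functions
of a partition of $\cV$. We call the parts \emph{blocks}. Each $\mathcal L_U$ is a
direct sum of Lagrangians, one for each block.

\begin{lemma}\label{kernel}
If $\partial n=0$, then $n$ is constant on blocks.
\end{lemma}

\begin{proof}
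Take the Lie algebra of $R_U^2$ over $\Q_p$, and divide by brackets with $I$. Its
commutator subalgebra is then $\Lambda^2(A_U/I)/\mathfrak h$, where $\mathfrak h$
is the image of $H_2(W_U;\Q)$. Lifts of cores are central. Let $l(a)$ be the sum of
the logarithms of the lifts of $a$. Then $l$ is $t$-equivariant, and
$a^r\sim b^{r'}$ implies $rl(a)=r'l(b)$. So the sum of $l$ over an orbit of
boundary circles is zero in the flipped case. For a half-edge it is
$d_ew_el_{[e]}$, where $l_{[e]}$ depends only on the class.

Let $\omega_v\in\Lambda^2(A_U/I)$ be the image of the fundamental class of
$F_{v,U}$. The surface relation says that $\omega_v$ is congruent modulo
$\mathfrak h$ to the sum of $l$ over the boundary of $v$. Thus $\partial n=0$
implies $\sum n_v\omega_v\in\mathfrak h$. This vector is $\Gamma$-invariant, so it
is zero by Proposition~\ref{levels}(3). This says that $n\mathcal L_U$ is
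orthogonal to $\mathcal L_U$, so $n\mathcal L_U\subset\mathcal L_U$.
\end{proof}

In particular, an orbit of tori is a block. If $v$ is pseudo-Anosov, then
$\partial(v+\iota v)=0$, so $\{v,\iota v\}$ is a union of blocks. It is a single
block, because the vectors in $\mathcal L_U$ are $\iota$-invariant and
$H^1(F_{v,U})\ne0$ for small $U$. All remaining blocks consist of periodic
vertices.

For a half-edge $e$, let $\theta_e\in\Q/\Z$ be the rotation number of
$\varphi^{d_e}$ on its circles.

\begin{lemma}\label{holes}
A block cannot have exactly one half-edge in a given class. If it has exactly two,
$e$ and $e'$, then $d_{e'}=d_e$, $w_{e'}=-w_e$, and $\theta_{e'}=-\theta_e$.
\end{lemma}

\begin{proof}
For pseudo-Anosov blocks this follows from $\iota$. Let $B$ be a periodic block,
and let $\varphi^{N_0}=1$ on $B$ with $p\nmid N_0$. Each $x\in\Gamma/U$ acts with
finite order on $B_U=\bigsqcup_{v\in B}F_{v,U}$ and preserves a Lagrangian. So its
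equivariant signature vanishes. By the $G$-signature theorem,
\begin{equation}\label{gsig}
\sum_y\cot(\alpha_y/2)=0,
\end{equation}
where $y$ runs over the isolated fixed points of $x$ and $\alpha_y$ is the rotation
angle.

The boundary torus of the mapping torus at $e$ has fundamental group
$\Lambda_e=\langle(0,1),(d_e,\theta_e)\rangle\subset\Z\times\Q$. Here $(0,1)$ is the
circle $a_e$, and $h_e=(N_0,0)$ is a regular orbit of the suspension flow. Let
$m_e$ be the order of $a_e$ in $G/U$. Then $(j,r)$ rotates the corresponding cap of
$B_U$ through $2\pi r/m_e$.

Choose a multiple $N=p^kN'$ of $N_0$, with $p\nmid N'$, such that in $\Gamma/U$ the
element $t^N$ is central and equals every $h_e^{N/N_0}$. Given an integer $j$,
choose $j'\equiv j$ mod $N_0$ with $p^k\mid j'$. If $x$ has degree $j'$, then
$x^{N'}$ lies in $G/U$ modulo $t^N$. Let $x_p$ be its unique $N'$-th root there. For
$x=(j',r)\in\Lambda_e$ we get $x_p=a_e^r$. If $x$ fixes a point outside the caps,
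then $x_p=1$.

Let $f$ be a test function for $\kappa$ and $\beta=r_0+p^n\Z_p$, where
$r_0\in\Q\cap\Z_p$ is nonzero and $n$ is large. Multiply \eqref{gsig} by $f(x_p)$
and sum over all $x$ of degree $j'$. There are $d_e|G/U|/m_e$ caps over $e$, so
\[
\sum_{e}\frac{d_e}{m_e}\sum_{r}\cot\frac{\pi r}{m_e}=0 .
\]
Here $e$ runs over the half-edges of $B$ in $\kappa$. The number $r$ runs modulo
$m_e\Z$, subject to $(j,r)\in\Lambda_e$ and $w_er\in\beta$.

If such $r$ exist, they form a coset $r_n+q_n\Z$, where $q_n=p^n|w_e|_p$. By the
multiplication formula for the cotangent, the term for $e$ is
$(d_e/q_n)\cot(\pi r_n/q_n)$. Let $n\to\infty$. If $(j,r_0/w_e)\in\Lambda_e$, we can
take $r_n=r_0/w_e$, and the limit is $d_ew_e/(\pi r_0)$. Otherwise
$(r_n-r_0/w_e)/q_n$ is a non-integer of bounded denominator, and the limit is zero.
Putting $\Lambda'_e=\langle(0,w_e),(d_e,w_e\theta_e)\rangle$, we conclude that
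\[
\sum_ed_ew_e\mathbf 1_{\Lambda'_e}=0\quad\text{on }\Z\times(\Q\setminus\{0\}).
\]
This sum cannot have exactly one term. If it has two, the lattices coincide and
the coefficients are opposite, which gives the assertion.
\end{proof}

\begin{lemma}\label{count}
Let $b$ be the number of blocks and $k$ the number of classes. Then $|\cV|=b+k$,
and each block has zero or two half-edges in each class. The numbers $d_e$ and
$|w_e|$ are constant on each class.
\end{lemma}

\begin{proof}
Form the bipartite graph which joins a block to each class in which it has a
half-edge. Let $i$ be its number of edges, and let $E$ be the number of edges of
the forest. Lemma~\ref{holes} gives $i\le E$. The bipartite graph has at most as
many components as the forest, namely $|\cV|-E$. Hence
\[
E\ge i\ge b+k-(|\cV|-E),
\]
so $|\cV|-b\ge k$. By Lemma~\ref{kernel}, $|\cV|-b\le\rk\partial\le k$. So equality
holds everywhere, and $i=E$ gives the second assertion.

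Call the two half-edges of a block in a class \emph{partners}. Edges and
partnerships link up into cycles. The same count, with cycles in place of classes,
shows that there are at most $|\cV|-b$ cycles. So each class is one cycle, and the
last assertion follows from Lemma~\ref{holes}.
\end{proof}

\begin{lemma}\label{screw}
The screw numbers of the edges in each class sum to zero.
\end{lemma}

\begin{proof}
Let $f$ be a test function on $G/U$ for the class $\kappa$ and a ball containing
one of its weights. Let $N\to\infty$ through sufficiently divisible integers. The
mapping torus $M_N$ of $\varphi^N$ has a homomorphism to $G/U$, obtained by killing
$t^N$. This homomorphism kills the closed orbits through the boundaries of pieces
and through periodic pieces.

Extend the $\rho$-invariant of \cite{APS} linearly from characters of $G/U$ to class
functions. Across a cobordism over $G/U$, it changes by an amount bounded in terms
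of $f$ and the second Betti number of the cover. The manifold $M_N$ bounds the
$N$-fold cyclic cover of $W$, with the mapping torus of $Y$ attached in the case of
$\Sigma'$. By the Wang sequence the relevant Betti number is bounded independently
of $N$. So $\rho(M_N,f)=O(1)$.

Let $M_N^0$ be obtained by omitting all the Dehn twists from $\varphi^N$. A twist of
order $m=Ns(a)$ is a $\mp1/m$-surgery on $a$. It can be produced by summing with a
lens space $L(m,1)$ and attaching one 2-handle, which identifies its generator with
$a^{\pm1}$. The homomorphism to $G/U$ extends, since $a^m\in U$. For a character
with value $e^{2\pi i\theta}$ on the generator, $0\le\theta<1$, the invariant of
$L(m,1)$ is $2m\theta(1-\theta)+O(1)$, up to a universal sign. Moreover
$\theta(1-\theta)=\frac16-\sum_{n\ne0}e^{2\pi in\theta}/(2\pi^2n^2)$, and $f(1)=0$.
Therefore
\[
\rho(M_N,f)=\rho(M_N^0,f)\pm\frac N{\pi^2}\sum_{a\in\kappa}s(a)
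\sum_{n\ne0}\frac{f(a^n)}{n^2}+O(1).
\]

Attach to $M^0_N\times I$ the mapping torus of the $I$-bundle defined by $\iota$.
This is a cobordism over $G/U$ with bounded Betti numbers. Its other end consists
of Anosov torus bundles and a product $S\times S^1$. The former contribute zero,
because $f$ vanishes on the images of their groups. The latter bounds
$S\times D^2$ over $G/U$. Hence $\rho(M_N^0,f)=O(1)$, and the coefficient of $N$
vanishes. By Lemma~\ref{count}, the inner sum is a positive number independent of
$a\in\kappa$, and all edges in $\kappa$ contain equally many cores.
\end{proof}

\subsection{The sequence of moves}
\begin{proof}[Proof of Proposition~\ref{fold}]
First consider an orbit of $d$ Anosov tori. By admissibility the return map has
trace $3$. So it is conjugate to $A^2$, where
$A=\bigl(\begin{smallmatrix}1&1\\1&0\end{smallmatrix}\bigr)$. After doubling $c$,
the involution $\varphi^dA^{-1}$ cancels the orbit. Moves for $c$ induce moves for
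$2c$, so we may ignore these tori.

Next compress all flipped cores. The involution $\iota$ extends freely over the new
disks, because it preserves no boundary circle. Each periodic vertex now has as its
quotient a sphere with cone points and holes, since $b_1=1$. The holes are its
half-edges.

We perform steps which preserve the forest property, the conclusions of
Lemmas~\ref{holes}--\ref{screw}, and equation \eqref{gsig} for the powers of
$\varphi$ on each capped periodic block. If the forest is nonempty, then some block
has one vertex or some class has one edge. For otherwise
\[
|\cV|/2\le|\cV|-b=k\le E/2<|\cV|/2 .
\]

\emph{Step A: a block consists of one vertex $v$.} If $v$ is pseudo-Anosov, cancel
it using $\iota$.

If $v$ is periodic, with period $n$, we claim that its cone points occur in pairs
with opposite rotations (compare \cite{Bon,EE}). Partner holes cancel in
\eqref{gsig}. Discard them and all opposite pairs of cone points, and let $m$ be the
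largest remaining order. If $m>2$, apply \eqref{gsig} to $\varphi^{n/m}$. This gives
a nontrivial integer relation among the numbers $\cot(\pi j/m)$ with $0<j<m/2$ and
$\gcd(j,m)=1$. These are linearly independent over $\Q$ \cite{Oka}, a contradiction.
So only points of order two remain. Their number is even, because the local
monodromies sum to zero in $\Z/n$. This proves the claim.

In the quotient sphere, enclose the pairs of cone points and the pairs of partner
holes in disjoint disks. Their boundaries have trivial monodromy. Compress along
their preimages. What remains of $v$ is a union of spheres and of untwisted annuli
joining partner holes.

In both cases $v$ disappears. The edges at partner half-edges are concatenated, and
their screw numbers add.

\emph{Step B: a class consists of one edge.} Its screw number is zero. Its two
halves are partners, so its ends $v,v'$ lie in one block. If they are periodic,
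merge them across the annuli into one periodic vertex. This removes two opposite
terms from \eqref{gsig}.

If they are pseudo-Anosov, then $v'=\iota v$. Composing $\iota$ with a power of
$\varphi$, we may assume that it takes one end of each annulus of the edge to the
other. Let $F_v$ be the union of the pieces in $v$. Then $\varphi$ extends over
$F_v\times I$, attached along $F_v$, $F_{v'}$, and these annuli. This is a
compression, along the doubles of arcs in $F_v$. Both vertices disappear, and their
other edges are concatenated in pairs as before.

Each step preserves $|\cV|=b+k$ and the other listed properties, and decreases
$|\cV|$. So we reach the empty surface.
\end{proof}

The steps may be taken in any available order, and each acts on one component of the
mapping torus. By Lemma~\ref{moves}, every component which occurs along the way bounds
a rational homology circle. In particular, this holds for each component of the
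mapping torus of $\Sigma'$.

\section{Proof of Theorem~\ref{unique}}\label{proof2}

Call a fibered pair \emph{minimal} if it has minimal genus in its class. Call it
\emph{prime} if it has positive genus and is not a sum of two pairs of positive
genus.

\begin{proposition}\label{primes}
Let $K_1,\dots,K_n$ be minimal prime pairs, with $n\ge1$. If their sum is
rationally slice, then $K_i=-K_j$ for some $i\ne j$.
\end{proposition}

A minimal pair is a sum of minimal primes, no two of which are inverse. If $K$ and
$K'$ are minimal and rationally concordant, apply the proposition repeatedly to
$K\#-K'$. It matches the summands of $K$ with those of $K'$, so $K=K'$. It also shows
that the only relations among minimal primes are those of the form $[P]+[-P]=0$. This
proves Theorem~\ref{unique}.

\begin{proof}[Proof of Proposition~\ref{primes}]
We induct on $n$. The case $n=1$ contradicts minimality. Apply Section~\ref{obs} to
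the sum. Each component of $\Sigma$ is the union of a planar surface $Z$, on which
the return map is the identity, and the surfaces $F_i$ of the $K_i$. Minimality has
the following consequence.

\begin{quote}
$(*)$ Consider an essential compression, or a cancellation of pseudo-Anosov pieces,
supported in the copies of one $F_i$. Then some closed component of the resulting
mapping torus bounds no rational homology circle.
\end{quote}
Otherwise we could fill in the closed components. By the computation in
Lemma~\ref{moves}, $K_i$ would then be rationally concordant to the pair containing
$\partial F_i$, which has smaller genus.

Cutting $Y$ along disks leaves compression bodies whose inner boundaries are unions
of components of $\Sigma'$. So by $(*)$ and the end of Section~\ref{proof}, each
$F_i$ is incompressible in $Y$. If $Z$ is compressible, then a proper subsum is
rationally slice, and we are done by induction. Assume that it is not.

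Decompose $\Sigma$ into the copies of $Z$, annuli around $\partial Z$, and the
Nielsen--Thurston decompositions of the $F_i$. We claim that this decomposition is
paired. Together with $\Sigma'$ it forms a useful boundary pattern on $Y$, since $Z$
and the $F_i$ are incompressible. By Johannson \cite[Corollary 27.6]{Joh}, a power of
$\varphi$ is isotopic to a map supported in the characteristic submanifold. So each
pseudo-Anosov piece of $\Sigma$ or $\Sigma'$ is a lid of an $I$-bundle whose lids are
pseudo-Anosov pieces. In a compression body, no such bundle joins $\Sigma'$ to
itself. Thus each sheet of $\Sigma$ is joined either to another sheet of $\Sigma$ or
to a sheet of $\Sigma'$, and each sheet of $\Sigma'$ occurs exactly once. The claim
now follows from Theorem~\ref{pairing}.

Run the procedure of Section~\ref{proof} on $\Sigma$. No core is flipped, by $(*)$
applied to a flipped orbit farthest from $Z$. An edge between periodic vertices has
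nonzero screw number. Inside $F_i$ this holds because the decomposition is minimal,
and on $\partial Z$ it holds because $K_i$ is prime. So, by $(*)$, the only step
available at the start is Step A at $Z$. It joins the $K_i$ in pairs, and each pair
meets along one new edge.

No later step can use an unchanged original edge or vertex, since that step would
have been available at the start. So each new edge is eventually removed by Step B,
and has screw number zero. If its ends $v,v'$ are pseudo-Anosov, then they are mirror
images, and the branches beyond them are joined in pairs along new edges.

If $v$ and $v'$ are periodic, then they are merged and later removed by Step A. No
two holes or cone points of $v$ are paired with each other in that step, since
compressing around that pair alone would contradict $(*)$. The same holds for $v'$.
So the holes and cone points of $v$ match those of $v'$, with opposite rotations. The
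two cyclic branched covers of the sphere are therefore mirror images. Again the
branches beyond them are joined in pairs along new edges.

By induction along the trees, the pieces of $K_i$ and of its mate $K_j$ correspond
under orientation-reversing conjugacies. Corresponding edges have opposite screw
numbers, including the edges at $\partial F_i$ and $\partial F_j$. Since the graphs
are trees, we can adjust the conjugacies by powers of the monodromy, working outward
from the boundary, until they fit together. Hence $K_j=-K_i$.
\end{proof}

\end{document}
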